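\documentclass[11pt]{amsart}
\usepackage{amssymb,amsmath,amsthm,mathtools}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{pro}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}{Definition}[section]
\newtheorem{remk}{Remark}[section]

\newcommand{\M}{\mathbb M}
\newcommand{\R}{\mathbb R}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\dv}{\operatorname{div}}
\newcommand{\adj}{\operatorname{adj}}
\numberwithin{equation}{section}

\begin{document}

\title[Finite-time singularities for gradient flows]{Finite-time singularities for convex and polyconvex gradient flows}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We construct smooth uniformly convex functions $F$ with bounded Hessian for which the gradient flow $u_t=\dv DF(Du)$, with smooth initial data and time-independent boundary values, becomes singular in finite time. Such examples exist in every dimension $n\ge 3$, and for strongly polyconvex $F$ in every dimension $n\ge 2$. The solution is smooth away from one point of space-time, where its singular part is homogeneous of degree $\gamma<1$. We obtain every $\gamma>2-n/2$ in the convex case and every $\gamma>1-n/2$ in the polyconvex case, and both ranges are optimal. In particular, the solution itself can become unbounded when $n\ge5$ and $n\ge 3$, respectively.
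\end{abstract}

\maketitle

\section{Introduction}

For integers $m,n\ge 2$, write $\M^{m\times n}$ for the real $m\times n$ matrices, with inner product $\langle\cdot,\cdot\rangle$. A function $F$ on this space and a bounded smooth domain $\Omega\subset\R^n$ determine the energy
\[
\mathcal E(u)=\int_\Omega F(Du)\,dx,\qquad u\colon\Omega\to\R^m .
\]
Its $L^2$ {\em gradient flow} with initial-boundary datum $u_0$ is the problem
\begin{equation}\label{ibvp}
\begin{cases}
u_t=\dv DF(Du)&\mbox{in $\Omega_T=\Omega\times(0,T)$,}\\
u=u_0&\mbox{on $(\Omega\times\{0\})\cup(\partial\Omega\times(0,T))$.}
\end{cases}
\end{equation}
By a {\em weak solution} we mean a distributional solution in $W^{1,2}(\Omega_T;\R^m)$ that attains the data as traces. We consider integrands satisfying
\begin{equation}\label{reg}
F\in C^\infty(\M^{m\times n}),\qquad \sup|D^2F|<\infty .
\end{equation}
Such a function is {\em uniformly convex} if $F(A)-\frac\nu2|A|^2$ is convex for some $\nu>0$. We call it {\em strongly polyconvex} if $F(A)-\frac\nu2|A|^2$ is a convex function of $A$ and its $2\times2$ minors. Either condition implies the uniform Legendre--Hadamard condition, so that the system is uniformly parabolic.

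For strongly polyconvex $F$, weak solutions of \eqref{ibvp} can be very irregular. Building on the elliptic examples of M\"uller \& \v Sver\'ak \cite{MSv} and Sz\'ekelyhidi \cite{Sz}, B.~Yan \cite{Y} found such functions on $\M^{2\times2}$ for which \eqref{ibvp} has infinitely many Lipschitz solutions. Guo, Kim \& Yan \cite{GKY} showed that these solutions can be nowhere $C^1$; see M\"uller, Rieger \& \v Sver\'ak \cite{MRS} for an earlier result with forcing. In the examples of \cite{GKY,Y} the datum $u_0$ can be taken affine. The irregular solutions then coexist with a classical solution that lives forever. This leaves a more basic question: {\em can the classical solution itself break down?}

The question is already of interest for uniformly convex $F$, where \eqref{ibvp} has exactly one weak solution \cite{Br} and convex integration has no role. Under \eqref{reg}, Ne\v cas \& \v Sver\'ak \cite{NS} proved that this solution is locally H\"older continuous if $n\le4$. They also proved that its gradient is locally H\"older continuous if $n\le 2$, so that it is smooth in the interior. In higher dimensions there are singular {\em stationary} solutions, due to Ne\v cas \cite{Ne}, \v Sver\'ak \& X.~Yan \cite{SY1,SY2} and Mooney \& Savin \cite{MoS}. Guerra \& Tione \cite{GT} have recently found a singular minimizer of a strongly polyconvex energy in the plane. All of these are singular from the start, and they do not show that a smooth solution can become singular in finite time.

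Finite-time singularities are known for parabolic systems whose coefficients depend on $u$ or are discontinuous in $(x,t)$; see Star\'a, John \& Mal\'y \cite{SJM}, Star\'a \& John \cite{SJ} and Mooney \cite{Mo}. To our knowledge, no example has been given for the gradient flow of a uniformly convex integrand $F(Du)$.

The purpose of this paper is to construct such examples and to determine exactly how strong their homogeneous singularities can be. Let $B$ be the unit ball of $\R^n$.

\begin{thm}\label{thm-convex}
Let $n\ge3$ and $2-\frac n2<\gamma<1$. There exist $m$, a uniformly convex function $F$ on $\M^{m\times n}$ satisfying \eqref{reg}, and $u_0\in C^\infty(\bar B;\R^m)$ such that the weak solution $u$ of \eqref{ibvp} in $B\times(0,2)$ has the following properties.
\begin{itemize}
\item[(a)] $u$ is smooth on $(\bar B\times[0,2])\setminus\{(0,1)\}$.
\item[(b)] For $|x|\le\frac12$ we have $u(x,t)=(U(x,t-1),\hat u(x,t))$, where $\hat u$ is smooth and $U(\lambda x,\lambda t)=\lambda^\gamma U(x,t)$ for all $\lambda>0$. Moreover, $n$ of the components of $U$ form a positive multiple of $(|x|^2+t^2)^{(\gamma-1)/2}x$. In particular, $\|Du(\cdot,t)\|_{L^\infty}$ is comparable to $|t-1|^{\gamma-1}$.
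\item[(c)] $\mathcal E(u(\cdot,t))+\int_0^t\int_B|u_t|^2=\mathcal E(u_0)$ for all $t\in[0,2]$.
\end{itemize}
\end{thm}

\begin{thm}\label{thm-poly}
Let $n\ge2$ and $1-\frac n2<\gamma<1$. There exist $m$, a strongly polyconvex function $F$ on $\M^{m\times n}$ satisfying \eqref{reg}, and $u_0\in C^\infty(\bar B;\R^m)$ such that \eqref{ibvp} has a weak solution in $B\times(0,2)$ with properties {\rm(a)--(c)}. No weak solution with these data has a gradient that is continuous on $\bar B\times[0,1]$.
\end{thm}

Neither lower bound on $\gamma$ can be relaxed (Remark \ref{sharp}). Together with \cite{NS}, Theorem \ref{thm-convex} settles the dimensions for uniformly convex flows: smooth data always give solutions that are smooth in the interior if and only if $n\le2$, and locally bounded if and only if $n\le4$. Theorem \ref{thm-poly} shows that neither positive result survives under polyconvexity. In the plane a smooth solution can lose any prescribed H\"older regularity, and for $n=3$ it can become unbounded. The number $m$ of components in our examples is large and depends on $n$ and $\gamma$.

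As in \cite{MoS,Ne,SY1,SY2}, we choose the solution first and then fit $F$ to it. The use of a quadratic null Lagrangian that is positive on differences of gradients is due to \v Sver\'ak \& X.~Yan \cite{SY1,SY2}. Letting it depend on the base point gives a continuous version of the inequalities solved in \cite{Sz} and \cite[Section 2]{Y}. The new ingredient is the scaling. Our solutions are not self-similar in the parabolic sense: $x$ and $t$ scale alike, so the singular core has width $|t-1|$ and $u_t$ is a term of lower order. Section \ref{s-sep} constructs space-time maps with the required positivity. Section \ref{s-flux} accounts exactly for $u_t$; there is a single obstruction, which we remove by adding components. Section \ref{s-F} constructs $F$, and Section \ref{s-proof} completes the proofs.

\section{Homogeneous maps separated by null Lagrangians}\label{s-sep}

We move the singular point to the origin and put
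\[
\mu=\gamma-1<0,\qquad \kappa=n+2\mu .
\]
The hypotheses of Theorems \ref{thm-convex} and \ref{thm-poly} read $\kappa>2$ and $\kappa>0$, respectively. We always assume $\kappa>0$. For $z=(x,t)\in\R^{n+1}\setminus\{0\}$ write
\[
\rho=|z|,\qquad \omega=z/\rho=(y,s)\in S^n,\qquad q=|x|^2,\qquad E=x\cdot D .
\]
The operators $D$ and $\dv$, applied to functions of $z$, act on $x$ only. When two points $z,z'$ are present, a prime denotes evaluation at $z'$. A function $g$ is {\em homogeneous of degree} $a$ if it is smooth on $\R^{n+1}\setminus\{0\}$ and $g(\lambda z)=\lambda^ag(z)$ for all $\lambda>0$.

The map $z\mapsto\zeta=\rho^\mu\omega$ is a diffeomorphism of $\R^{n+1}\setminus\{0\}$ that sends the origin to infinity. Set $\delta=\delta(z,z')=|\zeta-\zeta'|$, so that
\begin{equation}\label{delta}
\delta^2=(\rho^\mu-\rho'^\mu)^2+2(\rho\rho')^\mu(1-\omega\cdot\omega').
\end{equation}
A homogeneous function $g$ of degree $\mu$ has degree one in $\zeta$. Hence
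\begin{equation}\label{lip}
|g'-g|\le C\|g\|_{C^1(S^n)}\,\delta .
\end{equation}

A {\em quadratic null Lagrangian} is a linear combination $L$ of $2\times2$ minors. It satisfies $\dv DL(Dv)=0$ for every smooth $v$, and $X\mapsto L(PXR)$ is again a quadratic null Lagrangian for constant matrices $P,R$. For $X,Y\in\M^{n\times n}$ let
\[
\sigma(X,Y)=\tr X\,\tr Y-\tr(XY).
\]
Then $\sigma(X,X)$ is a quadratic null Lagrangian, and so is $\sigma(X,Y)$ as a function of the $2n\times n$ matrix with blocks $X$ and $Y$.

\begin{defn}
A vector-valued map $v$, homogeneous of degree $\gamma$, is {\em separated} by a finite set $\mathcal L$ of quadratic null Lagrangians if for each $z\ne0$ there is $L_z\in\mathcal L$ such that
\begin{equation}\label{sep}
L_z(Dv(z')-Dv(z))\ge\delta(z,z')^2\qquad\forall\,z'\ne0 .
\end{equation}
\end{defn}

\begin{pro}\label{pro-one}
If $\kappa>2$, there is a map separated by a single quadratic null Lagrangian.
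\end{pro}

\begin{proof}
Let $(\phi_0,\dots,\phi_{n+1})=\rho^\mu(1,\omega)$, and let $v$ consist of the blocks $v^j=\phi_jx$. For $X=(X^0,\dots,X^{n+1})$ with $X^j\in\M^{n\times n}$, put
\[
L^0(X)=\sigma(X^0,X^0),\qquad L^*(X)=\sum_{j=1}^{n+1}\sigma(X^j,X^j)-\sigma(X^0,X^0).
\]
For a scalar function $\phi$ we have $D(\phi x)=\phi I+x\otimes D\phi$. Therefore $\sigma(D(\phi x),D(\phi x)')$ equals
\begin{equation}\label{sigma}
(n-1)\big(n\phi\phi'+(E\phi)\phi'+\phi(E\phi)'\big)+x^TNx'-x'^TNx,
\end{equation}
where $N=D\phi\otimes(D\phi)'$. Only the antisymmetric part of $N$ contributes.

We evaluate this at $\rho=\rho'=1$, writing
\[
\tau=\omega\cdot\omega',\qquad \beta=|y|^2+|y'|^2,\qquad W=|y|^2|y'|^2-(y\cdot y')^2 .
\]
Since $D\phi_0=\mu y$, the bilinear form of $L^0$ at $(Dv,Dv')$ is
\begin{equation}\label{K0}
K_0=(n-1)(n+\mu\beta)+\mu^2W .
\end{equation}
For $j\ge1$ we have $D\phi_j=(\mu-1)\omega_jy+e_j$, with $e_{n+1}=0$. Summing over $j\ge1$ gives
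\begin{gather*}
\sum\phi_j\phi_j'=\tau,\qquad \sum(E\phi_j)\phi_j'=(\mu-1)|y|^2\tau+y\cdot y',\\
\sum D\phi_j\otimes(D\phi_j)'=(1-\mu)^2\tau\,y\otimes y'+\mbox{a symmetric matrix}.
\end{gather*}
Thus, by \eqref{sigma} and \eqref{K0}, the bilinear form of $L^*$ is
\[
K=-(n-1)\big(n+(\mu-1)\beta\big)(1-\tau)-(n-1)|y-y'|^2+\big((1-\mu)^2\tau-\mu^2\big)W .
\]
Now $0\le W\le|y-y'|^2$ and $n+(\mu-1)\beta\ge\kappa-2$, while
\[
(1-\mu)^2\tau-\mu^2\le1-2\mu=n+1-\kappa<n-1 .
\]
Hence $K\le-(n-1)(\kappa-2)(1-\tau)$, and $K=0$ when $\omega=\omega'$. By homogeneity, for all $z,z'$,
\begin{equation}\label{angular}
L^*(Dv'-Dv)\ge2(n-1)(\kappa-2)(\rho\rho')^\mu(1-\tau).
\end{equation}

Next let $a=\rho^\mu$ and $k=n+2\mu|y|^2\ge\kappa$. By symmetry we may assume $a\ge a'$. Formula \eqref{K0} gives
\begin{align*}
L^0(Dv'-Dv)&=(n-1)(a-a')\big(k(a-a')+a'(k-k')\big)-2\mu^2aa'W\\
&\ge\frac\kappa2(a-a')^2-Caa'(1-\tau),
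\end{align*}
because $|k-k'|^2+W\le C(1-\tau)$. In view of \eqref{delta} and \eqref{angular}, a multiple of $L^0+\Lambda L^*$ satisfies \eqref{sep} when $\Lambda$ is large.
\end{proof}

\begin{pro}\label{pro-many}
If $\kappa>0$, there is a map separated by a finite set of quadratic null Lagrangians.
\end{pro}

\begin{proof}
Fix $\omega_0\in S^n$ and let $\mathcal C_\epsilon=\{z\ne0:\omega\cdot\omega_0>1-\epsilon\}$ for $0<\epsilon<1$. It suffices to find one map and one $L$ satisfying \eqref{sep} for all $z$ in some $\mathcal C_\epsilon$ and all $z'\ne0$. Indeed, finitely many such cones cover $S^n$, and we may stack the corresponding maps. After a rotation of $x$, we may assume that $x_2=0$ at $\omega_0$, that $x_1\ge0$ at $\omega_0$ if $n=2$, and that $x_1=0$ at $\omega_0$ if $n\ge3$.

{\bf Step 1.} We find $v^1$, $L^1$ and $\epsilon$ for which \eqref{sep} holds when both points lie in $\mathcal C_\epsilon$.

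If $n\ge3$, let $\xi=x_1+ix_2$ and $l=z\cdot\omega_0$, and define
\[
w=l^{\mu-1}\big(\tfrac12\xi^2,\ x_3\xi,\dots,x_n\xi,\ t\xi\big),\qquad h=l^{\mu-1}(\xi,x_3,\dots,x_n,t).
\]
If $n=2$, then $0<\gamma<1$. In this case let $\xi=x_1+ix_2+ct$, with $c\in\R$ chosen so that $\xi(\omega_0)>0$, and define
\[
w=\big(\xi^\gamma/\gamma,\ t\xi^\mu/\mu\big),\qquad h=(\xi^\mu,\ t\xi^{\mu-1}).
\]
In both cases $w$ is defined on a cone around $\omega_0$ and has degree $\gamma$. It is holomorphic in $x_1+ix_2$, with derivative $h$.

Let $v^1$ consist of the real and imaginary parts of $w$, multiplied by a cutoff of degree zero that equals one near $\omega_0$. Let $L^1$ be the sum, over the components $w_j$, of the minors $\partial(\operatorname{Re}w_j,\operatorname{Im}w_j)/\partial(x_1,x_2)$. On a narrow cone, the Cauchy--Riemann equations give
\[
L^1(Dv^1(z')-Dv^1(z))=|h'-h|^2 .
\]
As a function of $\zeta$, the map $h$ has degree one, and its differential at $\omega_0$ is injective because $\mu\neq0$. This differential is nearly constant on the convex cone $\mathcal C_\epsilon$ for small $\epsilon$. So $|h'-h|\ge c_0\delta$ there for some $c_0>0$, and it remains to rescale $L^1$.

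{\bf Step 2.} We find $v^2$, $L^2$ and $\epsilon_1\in(0,\epsilon)$ such that
\begin{equation}\label{barrier}
v^2=0\ \mbox{in }\mathcal C_{\epsilon_1},\qquad L^2(Dv^2)\ge0,\qquad L^2(Dv^2)\ge\rho^{2\mu}\ \mbox{outside }\mathcal C_\epsilon .
\end{equation}
The field $V_0=\rho^{2\mu}x$ satisfies $\dv V_0\ge\kappa\rho^{2\mu}$. Choose a smooth nonincreasing function $\eta$ with $\eta=1$ on $(-\infty,1-\epsilon]$ and $\eta=0$ near $1$. Let $\Phi(z)$ be obtained from $z$ by replacing $x_2$ with $\tilde x_2=x_2\,\eta(\omega\cdot\omega_0)$. Then $\Phi(z)\ne0$, since $\Phi(z)=z$ outside $\mathcal C_\epsilon$ and $\Phi(z)\cdot\omega_0=z\cdot\omega_0>0$ inside. Write $D\Phi$ for the spatial Jacobian matrix of the spatial part of $\Phi$. We have
\[
\det D\Phi=\partial_2\tilde x_2=\eta-\dot\eta\,x_2^2\,(z\cdot\omega_0)\rho^{-3}\ge\eta\ge0 .
\]
Put $V=(\adj D\Phi)\,V_0\circ\Phi$. The Piola identity gives
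\[
\dv V=(\det D\Phi)\,(\dv V_0)\circ\Phi .
\]
This is nonnegative, and it is at least $\kappa\rho^{2\mu}$ outside $\mathcal C_\epsilon$. Near $\omega_0$ we have $\tilde x_2=0$, so $\adj D\Phi=e_2\otimes e_2$ and $V=0$.

Let $g=\rho^\mu x$. The matrix $P=(\dv g)I-Dg$ is invertible, since its eigenvalues are $(n-1)\rho^\mu$ and $(n-1+\mu|y|^2)\rho^\mu$, and $n-1+\mu>0$. The field $p=P^{-1}V$ is homogeneous of degree $\gamma$ and vanishes near $\omega_0$. Differentiating $V=Pp$ gives $\dv V=\sigma(Dp,Dg)$. Take a cutoff $\chi$ of degree zero that vanishes near $\omega_0$ and equals one near the support of $p$. Then $v^2=(p,\chi g)$ and $L^2(X,Y)=\sigma(X,Y)/\kappa$ satisfy \eqref{barrier}.

{\bf Step 3.} Let $v=(v^1,v^2)$, $L=4(L^1+\Lambda L^2)$ and $z\in\mathcal C_{\epsilon_1}$. Since $Dv^2(z)=0$, inequality \eqref{sep} holds for $z'\in\mathcal C_\epsilon$ by Step 1 and \eqref{barrier}. Taking $z'=\lambda z$ in Step 1 and letting $\lambda\to\infty$, we also get $L^1(Dv^1(z))\ge\rho^{2\mu}$. Hence, for every $z'$,
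\[
L^1(Dv^1(z')-Dv^1(z))\ge\tfrac12\rho^{2\mu}-C\rho'^{2\mu}.
\]
With $\Lambda=C+\frac12$ and $z'\notin\mathcal C_\epsilon$, we conclude that
\[
L(Dv'-Dv)\ge2(\rho^{2\mu}+\rho'^{2\mu})\ge\delta^2 .\qedhere
\]
\end{proof}

The next lemma replaces these maps by ones that are equivariant and are spatial divergences.

\begin{lem}\label{lem-poly}
In Propositions \ref{pro-one} and \ref{pro-many}, the separated map can be taken of the form
\begin{equation}\label{v-form}
v=(n+E)\Psi,\qquad \Psi=\rho^\gamma Y(\omega),
\end{equation}
where the components of $Y$ form an $L^2(S^n)$-orthonormal basis of the restrictions to $S^n$ of the polynomials of degree at most $N$, for some $N$.
\end{lem}

\begin{proof}
Let $g$ be a separated map. For $0<\epsilon<1$ the function
\[
\Psi_\epsilon(x,t)=\int_\epsilon^1\lambda^{n-1}g(\lambda x,t)\,d\lambda
\]
is homogeneous of degree $\gamma$, and $(n+E)\Psi_\epsilon=g-\epsilon^ng(\epsilon x,t)$. On $S^n$ we have $|(\epsilon x,t)|\ge\epsilon$. So the spatial gradient of $\epsilon^ng(\epsilon x,t)$ has $C^1(S^n)$ norm $O(\epsilon^{n+\mu})$, which tends to zero.

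Polynomials are dense in $C^3(S^n)$. Hence there are $N$ and a constant matrix $P$ such that $P\,Dv-Dg$ is as small as we wish in $C^1(S^n)$, with $v$ as in \eqref{v-form}. By \eqref{lip}, the null Lagrangians $X\mapsto2L(PX)$, $L\in\mathcal L$, separate $v$.
\end{proof}

\section{The construction of the flux}\label{s-flux}

Suppose that $u_t=\dv S$. If $S=DF(Du)$ for some $F$, then the one-form
\[
\theta[u,S]=\langle S,d(Du)\rangle
\]
must be exact, because it equals $d(F(Du))$. Here $d$ is the exterior derivative in $z$. The form $\theta$ is additive when pairs $(u,S)$ are stacked. Our aim is to add components to $v$ so that $\theta$ becomes closed.

For functions of $(q,t)$ we write
\[
\{a,b\}=a_qb_t-a_tb_q,\qquad \vartheta(b)=\{qb_t,b\},\qquad \mathcal T=n+2+E,
\]
and we note that $E=2q\partial_q$ on such functions.

\begin{lem}\label{lem-block}
Let $b$ and $\alpha$ be smooth functions of $(q,t)$, and set
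\[
S[b,\alpha]=\alpha I+\frac{2\alpha_q-b_t}{n-1}\,(qI-x\otimes x).
\]
Then $(bx)_t=\dv S[b,\alpha]$, and
\begin{equation}\label{dtheta}
d\theta\big[bx,S[b,\alpha]\big]=\big(\mathcal T\{\alpha,b\}-\vartheta(b)\big)\,dq\wedge dt .
\end{equation}
\end{lem}

\begin{proof}
The first claim follows from $\dv(\alpha I)=2\alpha_qx$ and from
\[
\dv\big(\psi(qI-x\otimes x)\big)=-(n-1)\psi x\qquad\mbox{for }\psi=\psi(q,t).
\]
For $x\neq 0$ let $P=x\otimes x/q$. Then
\begin{gather*}
D(bx)=(b+Eb)P+b(I-P),\\
S[b,\alpha]=\alpha P+\Big(\alpha+\frac{E\alpha-qb_t}{n-1}\Big)(I-P).
\end{gather*}
Since $\langle P,dP\rangle=\langle I,dP\rangle=0$, we obtain
\[
\theta=n\alpha\,db+(E\alpha)\,db+\alpha\,d(Eb)-qb_t\,db=(n+\mathsf L_E)(\alpha\,db)-qb_t\,db,
\]
where $\mathsf L_E$ is the Lie derivative along $E$. It commutes with $d$, and $\mathsf L_E(dq\wedge dt)=2\,dq\wedge dt$. This gives \eqref{dtheta}.
\end{proof}

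Thus the free function $\alpha$ can remove from $d\theta$ a term in the range of $\mathcal T$. Let $\mathcal P$ be the space of functions $\rho^{2\mu-2}p(s)$, with $p$ an even polynomial. A direct computation gives
\[
\mathcal T(\rho^{2\mu-2}s^{2j})=\rho^{2\mu-2}\big((\kappa-2j)s^{2j}+(2j+2-2\mu)s^{2j+2}\big).
\]
Since $2j+2-2\mu>0$, the range $\mathcal T\mathcal P$ has codimension one in $\mathcal P$. More precisely,
\begin{equation}\label{range}
\mathcal T\mathcal P=\ker\ell,
\end{equation}
where the linear functional $\ell$ is defined by $\ell(\rho^{2\mu-2}s^{2j})=\ell_j$ and
\[
\ell_0=1,\qquad \ell_{j+1}=\frac{2j-\kappa}{2j+2-2\mu}\,\ell_j .
\]
This functional is the obstruction mentioned in the introduction. It can be cancelled because it takes both signs on the functions $\vartheta(b)$.

\begin{lem}\label{lem-sign}
Let $b^-=\rho^\mu$. Let $b^+=\rho^\mu s$ if $\kappa\ge2$, and $b^+=\rho^\mu(1-\frac\mu2s^2)$ if $0<\kappa<2$. Then $\vartheta(b^\pm)\in\mathcal P$, and
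\[
\ell(\vartheta(b^-))<0<\ell(\vartheta(b^+)).
\]
\end{lem}

\begin{proof}
We have $\vartheta(b)=b_t^2+\frac12b_tEb_t-\frac12b_{tt}Eb$. If $b$ is homogeneous of degree $\mu$, then $Eb=\mu b-tb_t$ and $Eb_t=(\mu-1)b_t-tb_{tt}$. Hence
\[
2\vartheta(b)=(1+\mu)b_t^2-\mu\,b\,b_{tt}.
\]
For $b=\rho^\mu$ this is $\mu^2\rho^{2\mu-2}(3s^2-1)$. Since $\ell_1=-\kappa/(2-2\mu)<0$, we get $\ell(\vartheta(b^-))<0$.

For $b=\rho^\mu s$ we find
\[
2\vartheta(b)=\rho^{2\mu-2}\big(1+\mu-(1-\mu)(2-\mu)s^2+(1-\mu)(1-3\mu)s^4\big).
\]
So, if $\kappa\ge2$,
\[
2\ell(\vartheta(b))=1+\mu+\frac{(2-\mu)\kappa}2+\frac{(1-3\mu)\kappa(\kappa-2)}{4(2-\mu)}\ge3 .
\]

For $b=\rho^\mu(1-\frac\mu2s^2)$ we have $b_t=\frac12\mu(2-\mu)\rho^{\mu-1}s^3$. With $c=\frac12\mu^2(2-\mu)>0$, this gives
\[
2\vartheta(b)=c\,\rho^{2\mu-2}\Big(-3s^2+\big(4+\tfrac\mu2\big)s^4+\tfrac{2-3\mu}2s^6\Big).
\]
Therefore
\[
2\ell(\vartheta(b))=c\,|\ell_1|\Big(3-\frac{(4+\frac\mu2)(2-\kappa)}{2(2-\mu)}-\frac{(2-3\mu)(2-\kappa)(4-\kappa)}{8(2-\mu)(3-\mu)}\Big).
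\]
If $0<\kappa<2$, the first fraction is less than $2$ and the second is less than $1$.
\end{proof}

\begin{pro}\label{pro-flux}
Let $v$ be as in \eqref{v-form}. There are a map $u^1$, a matrix field $S^1$ and a function $f^1$, all smooth on $\R^{n+1}\setminus\{0\}$, with the following properties.
\begin{itemize}
\item[(i)] $u^1_t=\dv S^1$ and $df^1=\langle S^1,d(Du^1)\rangle$.
\item[(ii)] For $|x|\le\frac12$ we have $u^1=(v,\,c_-b^-x,\,c_+b^+x,\,|x|^2x)$ with constants $c_\pm>0$, and $S^1$ agrees there with a homogeneous field of degree $\gamma$.
\item[(iii)] $u^1$ is independent of $t$ for $|x|=1$.
\end{itemize}
\end{pro}

\begin{proof}
{\bf Step 1.} The field $S_v=\Psi_t\otimes x$ satisfies $\dv S_v=(n+E)\Psi_t=v_t$. We claim that
\begin{equation}\label{theta-v}
d\theta[v,S_v]=\vartheta_v\,dq\wedge dt\qquad\mbox{with }\vartheta_v\in\mathcal P .
\end{equation}
Each $R\in O(n+1)$ acts on $Y$ by a constant orthogonal matrix. Hence $\theta[v,S_v]$ is invariant under $O(n)$ acting on $x$, and it changes sign under $t\mapsto-t$. On $\{x\ne0\}$, an $O(n)$-invariant one-form is a combination of $dq$ and $dt$ with coefficients depending only on $(q,t)$. So $d\theta[v,S_v]=\vartheta_v(q,t)\,dq\wedge dt$, with $\vartheta_v$ even in $t$.

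The coefficient of $dx_1\wedge dt$ in this form is $2x_1\vartheta_v$. By \eqref{v-form}, it equals $\rho^{2\mu-1}$ times a polynomial in $\omega$. On the circle $\omega=(y_1e_1,s)$ this polynomial is odd in $y_1$. Since $y_1^2=1-s^2$, it equals $y_1$ times a polynomial in $s$. This proves \eqref{theta-v}.

{\bf Step 2.} By Lemma \ref{lem-sign} we can choose $c_\pm>0$ so that $b_1=c_-b^-$ and $b_2=c_+b^+$ satisfy
\[
\ell\big(\vartheta(b_1)+\vartheta(b_2)-\vartheta_v\big)=0 .
\]
By \eqref{range}, $\vartheta(b_1)+\vartheta(b_2)-\vartheta_v=\mathcal Te$ for some $e\in\mathcal P$. For $\alpha=\rho^{\mu+1}a(s)$ we have
\[
\{\alpha,b_1\}=-\tfrac12c_-\mu\,\rho^{2\mu-2}\,\frac{da}{ds}.
\]
So there is a polynomial $a$ with $\{\alpha,b_1\}=e$. By Lemma \ref{lem-block}, the homogeneous pair
\begin{equation}\label{hom}
U=(v,\,b_1x,\,b_2x),\qquad S_U=\big(S_v,\,S[b_1,\alpha],\,S[b_2,0]\big)
\end{equation}
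satisfies $U_t=\dv S_U$ and $d\theta[U,S_U]=0$. Both $U$ and $S_U$ have degree $\gamma$.

{\bf Step 3.} Let $\chi(q)$ be smooth, with $\chi=1$ for $q\le\frac14$ and $\chi=0$ for $q\ge\frac12$. Replace $\Psi,b_1,b_2,\alpha$ by their products with $\chi$ in the definitions of $v$, $S_v$ and \eqref{hom}. The resulting pair $(\tilde U,\tilde S)$ still satisfies $\tilde U_t=\dv\tilde S$, and its one-form is still $O(n)$-invariant. Hence $d\theta[\tilde U,\tilde S]=\vartheta_*\,dq\wedge dt$, where $\vartheta_*$ is a smooth function of $(q,t)$ that vanishes for $q\le\frac14$. Regarding it as a function of $(x,t)$, define
\[
\alpha_*(x,t)=\int_0^t\int_0^1\lambda^{n+1}\vartheta_*(\lambda x,\tau)\,d\lambda\,d\tau .
\]
Then $\alpha_*$ is a smooth function of $(q,t)$ that vanishes for $q\le\frac14$, and
\[
\mathcal T\{\alpha_*,q\}=-\mathcal T\partial_t\alpha_*=-\vartheta_* .
\]
Put $u^1=(\tilde U,qx)$ and $S^1=(\tilde S,S[q,\alpha_*])$. Since $\vartheta(q)=0$, Lemma \ref{lem-block} shows that $\theta[u^1,S^1]$ is closed. It is exact because $\R^{n+1}\setminus\{0\}$ is simply connected. This proves (i), and (ii) and (iii) hold by construction.
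\end{proof}

\section{The construction of convex and polyconvex functions $F$}\label{s-F}

We now extend first-order data from an unbounded submanifold of $\M^{m\times n}$, keeping the Hessian bounded. The bound on the Hessian of the envelope in Step 4 is a standard observation; compare \cite{BKK}.

Let $r_0>0$ and $\mathcal O=\{\zeta\in\R^{n+1}:|\zeta|\ge r_0\}$. Suppose that $A,S\colon\mathcal O\to\M^{m\times n}$ and $f\colon\mathcal O\to\R$ are smooth, that each derivative of $A$ and $S$ of positive order is bounded, and that $df=\langle S,dA\rangle$. Put
\[
R(\zeta,\zeta')=f'-f-\langle S,A'-A\rangle .
\]
Any two points of $\mathcal O$ are joined in $\mathcal O$ by a curve of length at most $C|\zeta'-\zeta|$. Integrating along this curve gives
\begin{equation}\label{whitney}
|A'-A|+|S'-S|\le C|\zeta'-\zeta|,\qquad |R(\zeta,\zeta')|\le C|\zeta'-\zeta|^2 .
\end{equation}

\begin{pro}\label{pro-ext}
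In this setting, assume that there are $c_0>0$ and a bounded family of quadratic null Lagrangians $L_\zeta$ such that, for all $\zeta,\zeta'\in\mathcal O$,
\begin{equation}\label{jets}
|A'-A|\ge c_0|\zeta'-\zeta|,\qquad R(\zeta,\zeta')+L_\zeta(A'-A)\ge c_0|A'-A|^2 .
\end{equation}
Then for each $r_*>r_0$ there is a strongly polyconvex $F$ satisfying \eqref{reg} and
\[
DF(A(\zeta))=S(\zeta)\qquad\forall\,|\zeta|\ge r_* .
\]
If all the $L_\zeta$ vanish, $F$ can be taken uniformly convex.
\end{pro}

\begin{proof}
Let $\Sigma=\{A(\zeta):|\zeta|\ge r_*\}$, and let $\Sigma_r$ be its open $r$-neighborhood. For a large constant $\Lambda$ define
\[
g(\zeta,X)=f+\langle S,X-A\rangle+\Lambda|X-A|^2,\qquad \Gamma(X)=\inf_{\zeta\in\mathcal O}g(\zeta,X).
\]

{\bf Step 1.} We have the identity
\[
g(\zeta',X)-f-\langle S,X-A\rangle=R(\zeta,\zeta')+\langle S'-S,X-A'\rangle+\Lambda|X-A'|^2 .
\]
Also $|S'-S|\le C|A'-A|$, and
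\[
L_\zeta(X-A)\ge L_\zeta(A'-A)-C|A'-A||X-A'|-C|X-A'|^2 .
\]
So \eqref{jets} and Young's inequality give, for large $\Lambda$,
\begin{equation}\label{g-lower}
g(\zeta',X)-f-\langle S,X-A\rangle+L_\zeta(X-A)\ge\frac{c_0}2\big(|A'-A|^2+|X-A'|^2\big).
\end{equation}
Consequently $\Gamma$ is finite, and
\begin{equation}\label{G-bounds}
\frac{c_0}4|X-A|^2-L_\zeta(X-A)\le\Gamma(X)-f-\langle S,X-A\rangle\le\Lambda|X-A|^2 .
\end{equation}
In particular, $\Gamma(A)=f$ and $D\Gamma(A)=S$.

{\bf Step 2.} We show that $\Gamma$ is smooth in some $\Sigma_{r_1}$, with bounded derivatives of each order at least two. If $g(\zeta',X)\le g(\zeta,X)$, then \eqref{g-lower} and \eqref{jets} give $|\zeta'-\zeta|\le C|X-A(\zeta)|$. Hence the infimum defining $\Gamma(X)$ is attained, and every minimizer satisfies this bound.

Since $df=\langle S,dA\rangle$, we have
\[
\partial_{\zeta_i}g=\langle\partial_iS-2\Lambda\partial_iA,\,X-A\rangle .
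\]
All derivatives of this function are bounded where $|X-A(\zeta)|\le1$. At $X=A(\zeta)$, the Hessian of $g$ in $\zeta$ has entries
\[
2\Lambda\langle\partial_iA,\partial_jA\rangle-\langle\partial_iS,\partial_jA\rangle,
\]
so it is at least the identity when $\Lambda$ is large. We now fix $\Lambda$. For small $r_1$ and $X\in\Sigma_{r_1}$, the minimizer $\zeta(X)$ is therefore interior and unique. By the implicit function theorem it is smooth in $X$, with bounded derivatives. The claim follows from the formula $D\Gamma(X)=S+2\Lambda(X-A)$, evaluated at $\zeta(X)$.

{\bf Step 3.} Let $\nu=c_0/8$. We show that there is $r\in(0,r_1)$ with the following property: if $A=A(\zeta)\in\Sigma$ and $|X-A|<r$, then for every matrix $Z$,
\begin{equation}\label{support}
\Gamma(Z)-\Gamma(X)-\langle D\Gamma(X),Z-X\rangle+L_\zeta(Z-X)\ge\nu|Z-X|^2 .
\end{equation}
By \eqref{G-bounds}, this holds at $X=A$ with $2\nu$ in place of $\nu$. Hence $D^2(\Gamma+L_\zeta)\ge4\nu I$ at $A$. By Step 2, we have $D^2(\Gamma+L_\zeta)\ge2\nu I$ on a ball around $A$ of some fixed radius $2r_2$. This proves \eqref{support} when $r\le r_2$ and $|Z-X|\le r_2$.

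In general, the left side of \eqref{support} differs from its value at $X=A$ by at most $Cr(r+|Z-X|)$. This proves \eqref{support} for $|Z-X|\ge r_2$, provided $r$ is small compared with $r_2$.

{\bf Step 4.} Let $\mathcal A$ be the set of sums of an affine function and a quadratic null Lagrangian. If all the $L_\zeta$ vanish, let $\mathcal A$ be the set of affine functions instead. In either case $\mathcal A$ is a linear space that is invariant under translations. Put $h(X)=\Gamma(X)-\nu|X|^2$ and
\[
G=\sup\{P\in\mathcal A:P\le h\}.
\]
By \eqref{support}, $G$ is finite and $G=h$ in $\Sigma_r$. It is a convex function of $X$ and its $2\times2$ minors, and in the second case it is convex. Its convolution $G_\epsilon$ with an even standard mollifier has the same property, since a translation of $X$ acts affinely on $X$ and its minors.

The function $\Gamma(X)-\Lambda|X|^2$ is an infimum of affine functions, so it is concave. Thus
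\[
h(X+H)+h(X-H)\le2h(X)+2\Lambda|H|^2 .
\]
If $P_1,P_2\in\mathcal A$ lie below $h$, it follows that so does $\frac12(P_1(\cdot+H)+P_2(\cdot-H))-\Lambda|H|^2$. Hence $G$ satisfies the same inequality as $h$, and $D^2G_\epsilon\le2\Lambda I$. The diagonal entries of $D^2G_\epsilon$ are nonnegative by rank-one convexity. So the nonnegative matrix $2\Lambda I-D^2G_\epsilon$ has trace at most $2\Lambda mn$, and $D^2G_\epsilon$ is bounded.

Finally, let $\psi$ be a smooth function with bounded derivatives that is supported in $\Sigma_{r/2}$ and equals one near $\Sigma$. Define
\[
F(X)=\nu|X|^2+G_\epsilon(X)+\psi(X)\big(G(X)-G_\epsilon(X)\big).
\]
By Step 2 and the evenness of the mollifier, the last term is smooth and has $C^2$ norm $O(\epsilon^2)$. For small $\epsilon$, its sum with $\frac\nu2|X|^2$ is therefore convex. So $F$ satisfies \eqref{reg} and is strongly polyconvex, or uniformly convex in the second case. Since $F=\Gamma$ near $\Sigma$, Step 1 gives $DF(A)=S$ there.
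\end{proof}

\section{The solution $u$ and proof of the main theorems}\label{s-proof}

We need one more group of components, which records the point $z$ without disturbing the boundary condition.

\begin{lem}\label{lem-heat}
There is a smooth vector-valued solution $w$ of $w_t=\Delta w$ on $\R^{n+1}$, independent of $t$ for $|x|=1$, such that for some $c>0$,
\[
|Dw(z')-Dw(z)|\ge c|z'-z|\qquad\mbox{whenever }|z|,|z'|\le2 .
\]
\end{lem}

\begin{proof}
Let $\lambda>0$ be a radial Neumann eigenvalue of $B$. Let $\varphi$ be the entire radial solution of $-\Delta\varphi=\lambda\varphi$ with $\varphi(0)=1$, so that $D\varphi=0$ on $\partial B$. The Hessian $D^2\varphi$ never vanishes. At the origin its trace is $-\lambda$. At any other point, its vanishing would force $\varphi$ and its radial derivative to vanish together, contradicting uniqueness for the radial equation.

Let $w$ consist of $e^{-\lambda t}D\varphi$ and the harmonic polynomials $x_ix_j$, $i<j$. The gradients of the polynomials control $|x'-x|$, and
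\[
|e^{-\lambda t'}D^2\varphi(x')-e^{-\lambda t}D^2\varphi(x)|\ge c|t'-t|-C|x'-x| .\qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorems \ref{thm-convex} and \ref{thm-poly}]
Let $v$ and $\mathcal L$ be given by Lemma \ref{lem-poly}, with $\mathcal L$ consisting of one element if $\kappa>2$. Let $u^1,S^1,f^1$ be as in Proposition \ref{pro-flux}. For a constant $\Lambda_2\ge1$, set
\[
u=(u^1,\Lambda_2w),\qquad S=(S^1,\Lambda_2Dw),\qquad f=f^1+\tfrac12\Lambda_2^2|Dw|^2,
\]
and let $A=Du$. Away from the origin we have $u_t=\dv S$ and $df=\langle S,dA\rangle$.

{\bf Step 1: the function $F$.} We regard these objects, for $0<\rho\le2$, as functions of $\zeta\in\mathcal O=\{|\zeta|\ge2^\mu\}$. Each entry of $A$ and $S$ is the sum of a smooth function of $z$ and a homogeneous function of degree $\mu$ or $\mu+1$. As functions of $\zeta$, the homogeneous parts have degree $1$ or $1+1/\mu<1$, and $z$ has degree $1/\mu<0$. Hence all derivatives in $\zeta$ of positive order are bounded on $\mathcal O$.

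Let $R^1$ be the remainder $R$ of Section \ref{s-F} for the triple $(Du^1,S^1,f^1)$. By \eqref{whitney}, $|R^1|\le C_1\delta^2$. Let $\tilde v$ be the first block of $u^1$. It differs from $v$ by a smooth function, so \eqref{sep} and \eqref{lip} give
\begin{equation}\label{cut}
L_z(D\tilde v'-D\tilde v)\ge\tfrac12\delta^2-C|z'-z|^2 .
\end{equation}
Define $L_\zeta$ to be $(2C_1+2)L_z$, applied to the first block of rows. Since
\[
R=R^1+\tfrac12\Lambda_2^2|Dw'-Dw|^2,
\]
Lemma \ref{lem-heat} and \eqref{cut} show that $R+L_\zeta(A'-A)\ge\delta^2$ once $\Lambda_2$ is large. Fix such a $\Lambda_2$. The same two estimates give
\[
\delta^2\le C|D\tilde v'-D\tilde v|^2+C|z'-z|^2\le C|A'-A|^2,
\]
while $|A'-A|\le C\delta$ by \eqref{whitney}. Thus \eqref{jets} holds.

Proposition \ref{pro-ext} now provides a strongly polyconvex $F$ satisfying \eqref{reg} with $DF(Du)=S$ for $0<\rho\le\frac32$.

If $\kappa>2$, then $L_\zeta=L$ is independent of $\zeta$. In this case we replace $(f,S)$ by $(f+L(A),\,S+DL(A))$. This adds $L(A'-A)$ to $R$, so the new data satisfy \eqref{jets} with zero null Lagrangians. It does not change $\dv S$. Hence we obtain a uniformly convex $F$.

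In both cases,
\begin{equation}\label{pde}
u_t=\dv DF(Du)\qquad\mbox{in }(\bar B\times[-1,1])\setminus\{0\}.
\end{equation}

{\bf Step 2: properties of $u$.} By Proposition \ref{pro-flux}(iii) and Lemma \ref{lem-heat}, the boundary values of $u$ do not depend on $t$. Put $u_0=u(\cdot,-1)$. After shifting time by one, (a) and (b) follow from Proposition \ref{pro-flux}(ii).

Before this shift, on $\bar B\times[-1,1]$ we have
\[
|u|+|u_t|+|Du|+|DF(Du)|\le C\rho^\mu\le C|x|^\mu,
\]
and $|x|^\mu\in L^2(B)$ because $\kappa>0$. Cutting a test function off in $\{\rho<r\}$ produces an error $O(r^{n+\mu})$, which tends to zero. Hence $u$ is a weak solution across the origin.

For $t\ne0$, multiplying \eqref{pde} by $u_t$ gives $\frac d{dt}\mathcal E(u)=-\int_B|u_t|^2$. The energy is continuous at $t=0$ by dominated convergence. This proves (c).

{\bf Step 3: uniqueness.} If $F$ is convex, the monotonicity of $DF$ shows that $u$ is the only weak solution. In the polyconvex case, return to the time interval $(0,2)$, and suppose that a weak solution $\bar u$ has a continuous gradient on $\bar B\times[0,1]$. For each $t_0<1$, the difference $u-\bar u$ solves a linear parabolic system on $B\times(0,t_0)$ with zero data. Its coefficients are uniformly continuous and satisfy the uniform Legendre--Hadamard condition. G\aa rding's inequality and Gronwall's lemma give $\bar u=u$ for $t<1$. This contradicts (b).
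\end{proof}

\begin{remk}\label{sharp}
The ranges of $\gamma$ are optimal. Let $F$ satisfy \eqref{reg}, and let $u$ be a solution of \eqref{ibvp} satisfying (a) and (b) for some $\gamma<1$.

Suppose that $F$ is strongly polyconvex. Then $F(A)-\frac\nu2|A|^2$ lies above the sum of an affine function and a quadratic null Lagrangian, whose integral is fixed by the boundary values. Since the energy is nonincreasing for $t<1$, the gradient $Du(\cdot,t)$ is bounded in $L^2(B)$. By Fatou's lemma, $|x|^{\gamma-1}x\in W^{1,2}$ near the origin. This forces $\gamma>1-n/2$.

Suppose that $F$ is uniformly convex. Differentiating the system in $t$ and testing with $u_t$ shows that $\|u_t(\cdot,t)\|_{L^2}$ is nonincreasing for $t<1$. Differentiating in $x$ gives the Caccioppoli estimate
\[
\int_{|x|<1/2}|D^2u|^2\,dx\le C\int_B\big(|Du|^2+|u_t|^2\big)\,dx .
\]
Hence $|x|^{\gamma-1}x\in W^{2,2}$ near the origin. This forces $\gamma>2-n/2$.
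\end{remk}

\begin{remk}
The construction uses many components. We do not know whether a smooth solution can become singular for a strongly polyconvex function on $\M^{2\times2}$, the setting of \cite{Y}. Nor do we know whether the singularities constructed here persist under small perturbations of $u_0$.
\end{remk}

\end{document}
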